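\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}

\title[Beyond the square-root barrier]{Spanning subgraphs of pseudorandom graphs\\ beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for all $c,\eta>0$ there is an $s$ such that the following holds for every $k$ and all large $n$. If $p\ge n^{-(1-\eta)/k}$, and any $j\le s$ vertices of an $n$-vertex graph have $(1\pm n^{-c})p^jn$ common neighbours, then the graph contains the $k$th power of a Hamilton cycle, as well as every $n$-vertex graph of maximum degree at most $k$. The order $s$ of the hypothesis does not depend on $k$. For powers of cycles the exponent is asymptotically optimal, since the threshold in the random graph is $n^{-1/k}$.

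In particular, multiplicative subgroups of $\FF_q$ of size $q^{1-(1-o(1))/k}$ contain all spanning additive patterns of these two kinds. The results of Allen, B\"ottcher, H\`an, Kohayakawa and Person required size $q^{1-1/(3k+O(1))}$.
\end{abstract}

\maketitle

\section{Introduction and results}

The \emph{$k$th power} of a graph joins all pairs of vertices at distance at most $k$. In the random graph $G(n,p)$ the $k$th power of a Hamilton cycle has threshold $n^{-1/k}$, as shown by Riordan~\cite{Rio} for $k\ge3$ and by Kahn, Narayanan and Park~\cite{KNP} for $k=2$. This is the density at which a given set of $k$ vertices begins to have common neighbours. A logarithmic factor more suffices for $G(n,p)$ to contain all $n$-vertex graphs of maximum degree $k\ge3$, see~\cite{DKRR}. In this paper we show that a simple deterministic condition gives both conclusions at asymptotically the same exponent.

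\subsection{Pseudorandom graphs}

The search for verifiable conditions that can stand in for randomness goes back to Thomason~\cite{Tho}. The most common condition is spectral. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular $n$-vertex graph whose non-trivial eigenvalues have absolute value at most $\lambda$. Write $p=d/n$ and let $\eps$ be a small constant. Such a graph is Hamiltonian if $\lambda\le\eps pn$, by a theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}. Morris~\cite{Mor} proved that it has a $K_{k+1}$-factor if $\lambda\le\eps p^kn$ and $(k+1)\mid n$. This is tight for $k=2$ and $k=3$, by constructions of Alon~\cite{Alon} and of Han, Ihringer and Van Maldeghem~\cite{HIV}.

Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP} found the $k$th power of a Hamilton cycle when $k\ge3$ and $\lambda\le\eps p^{3k/2}n$. They made a conjecture which would lower this exponent to $k+1/2$. In~\cite{Blow} they embedded all spanning graphs of maximum degree $k\ge3$ when $\lambda\le\eps p^{(3k+1)/2}n$.

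Since $\lambda=\Omega(\sqrt{pn})$ for $p\le1/2$, none of these bounds, proved or conjectured, applies when $p\ll n^{-1/(2k-1)}$. The reason is a square-root barrier. Embedding a $k$th power means working inside neighbourhoods of size $p^kn$, and the expander mixing lemma says nothing about sets smaller than $\sqrt n$. Algebraic graphs meet the same barrier: Weil's bound, used as in~\cite{BT}, determines the number of common neighbours of $j$ vertices only while $p^jn\gg\sqrt n$.

\subsection{Our results}

We write $N(T)$ for the set of common neighbours of $T$, so that $N(\emptyset)=V(G)$.

\begin{definition}
Let $0<p\le1$. An $n$-vertex graph $G$ is \emph{$(p,s,\theta)$-typical} if $|N(T)|=(1\pm\theta)p^{|T|}n$ for every set $T$ of at most $s$ vertices.
\end{definition}

Conditions of this kind were used by Kohayakawa, R\"odl and Sissokho~\cite{KRS} and by Keevash~\cite{Kee}, among others, with an order $s$ that grows with the graph to be embedded. Our main result says that a fixed order suffices for all $k$.

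\begin{theorem}\label{thm:main}
For all $c,\eta>0$ there is an $s$ such that the following holds for every $k$ and all sufficiently large $n$. If $p\ge n^{-(1-\eta)/k}$, then every $(p,s,n^{-c})$-typical graph on $n$ vertices contains the $k$th power of a Hamilton cycle.
\end{theorem}

The constant $1-\eta$ cannot be replaced by $1$. Indeed, if $c<1/2$, $k>s/(1-2c)$ and $p=n^{-1/k}$, then with high probability $G(n,p)$ is $(p,s,n^{-c})$-typical, by Chernoff's inequality, and has no $k$th power of a Hamilton cycle, because $n!\,p^{kn}\to0$.

The same hypothesis gives universality.

\begin{theorem}\label{thm:univ}
For all $c,\eta>0$ there is an $s$ such that the following holds for every $k$ and all sufficiently large $n$. If $p\ge n^{-(1-\eta)/k}$, then every $(p,s,n^{-c})$-typical graph on $n$ vertices contains every $n$-vertex graph of maximum degree at most $k$.
\end{theorem}

For large $k$ the hypothesis concerns only neighbourhoods of size $n^{1-o_k(1)}$, while the embeddings use neighbourhoods of size $n^\eta$. The hypothesis is not comparable with an eigenvalue bound. It controls $s$-tuples rather than pairs, but it tolerates an independent set of size $n^{1-2c}$. So our theorems do not determine the best eigenvalue condition. They do apply to the classical graphs defined by multiplicative characters. For example, we obtain the following for a problem of Alon and Bourgain~\cite{AB}.

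\begin{corollary}\label{cor:groups}
For every $\eta>0$ there is a $k_0$ such that the following holds for all $k\ge k_0$ and all sufficiently large prime powers $q$. Let $A$ be a multiplicative subgroup of $\FF_q$ with $|A|\ge q^{1-(1-\eta)/k}$. Let $H$ be a graph on $|A|$ vertices which is the $k$th power of a cycle or has maximum degree at most $k$. Then there is a bijection $\varphi\colon V(H)\to A$ with $\varphi(u)+\varphi(v)\in A$ for all $uv\in E(H)$.
\end{corollary}

\begin{proof}
Let $s$ serve in both theorems for the constants $1/4$ and $\eta/2$, and let $k\ge\max\{5(s+1),2/\eta\}$. Put $n=|A|$ and $p=n/(q-1)$, so that $p\ge n^{-(1-\eta/2)/k}$. Join distinct $x,y\in A$ when $x+y\in A$.

Weil's bound~\cite[Theorem 5.41]{LN} states that $|\sum_x\chi(f(x))|\le(t-1)\sqrt q$ if $\chi$ is a multiplicative character of order $m>1$ and $f$ is monic, has $t$ distinct roots and is not an $m$th power. Expand $\one_A(x)\prod_{a\in T}\one_A(x+a)$ in the characters that are trivial on $A$. For $T\subseteq A$ with $|T|\le s$ this gives $|N(T)|=p^{|T|}n+O_s(\sqrt q)$. As $p^{s+1}\ge q^{-1/5}$, the graph is $(p,s,n^{-1/4})$-typical.
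\end{proof}

The previous bounds were $|A|\ge Cq^{1-1/(3k+2)}$ for powers of cycles~\cite{ABHKP} and $|A|\ge Cq^{1-1/(3k+3)}$ for maximum degree $k$~\cite{Blow}. The conjecture of~\cite{ABHKP}, combined with the eigenvalue bound, would give $Cq^{1-1/(2k+3)}$. The same calculation applies to generalised Paley graphs and to norm graphs.

\subsection{Organisation}

Section~\ref{sec:main} states the main lemmas and derives Theorem~\ref{thm:main} from them. The central Inheritance lemma is proved in Section~\ref{sec:inherit}, and the other two in Section~\ref{sec:connect}. Section~\ref{sec:univ} proves Theorem~\ref{thm:univ}, and Section~\ref{sec:conc} lists some open problems.

\section{Main lemmas and proof of the main theorem}\label{sec:main}

\subsection{Notation and constants}

We may assume $c,\eta\le1/2$. Set
\[
\gamma=\min\{c,\eta\}/10,\qquad \tau=\lceil100/\gamma\rceil,\qquad \sigma=\gamma/(2\tau),\qquad \eps_t=n^{-\gamma+t\sigma}\quad(0\le t\le\tau),
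\]
and from now on let $\eps=\eps_\tau=n^{-\gamma/2}$. Put $r_\tau=3$ and, for $t=\tau,\dots,1$,
\[
m_t=2\lceil(r_t+3)/\sigma\rceil,\qquad r_{t-1}=r_t+9m_t.
\]
Choose $s$ sufficiently large in terms of $\gamma$, $\tau$ and $r_0$. None of these constants depends on $k$.

Throughout, $G$ is a $(p,s,n^{-c})$-typical graph on an $n$-set $V$, with $p\ge n^{-(1-\eta)/k}$. Typicality forces $p^sn\ge1/2$, so $p\ge n^{-2/s}$. Hence the assumption on $p$ is automatic for $k\le s/4$. Since both conclusions get stronger as $k$ grows, we may assume $k\ge\lfloor s/4\rfloor$. With $b=\lfloor2k/\tau\rfloor$ we then have
\begin{equation}\label{eq:const}
\tau b\ge k+2,\qquad p^{-(b+r_0)}\le n^{\gamma/25},\qquad p^{k+2}n\ge n^{9\gamma}.
\end{equation}
In particular $\eps=o(p)$. Asymptotic notation refers to $n\to\infty$. Implied constants may depend on $k$ and on the other fixed parameters, but not on $p$.

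A set $S\subseteq V$ is \emph{$(r,\theta)$-uniform for} $\Omega\subseteq V$ if
\[
|S\cap N(T)|=(1\pm\theta)p^{|T|}|S|\qquad\text{for all $T\subseteq\Omega$ with $|T|\le r$.}
\]
We abbreviate $(r_t,\eps_t)$-uniform to \emph{$t$-uniform}. Every $t$-uniform set is $(3,\eps)$-uniform, and $V$ is $0$-uniform for $V$. An \emph{embedding} is an injective homomorphism. For a map $x=(x_u)$ we write $x_B=\{x_u\colon u\in B\}$. An \emph{$h$-path} is the $h$th power of a path.

\subsection{Outline of the proof}

We cut a set of $k$ vertices into at most $\tau$ blocks of size $b$, and pass to its common neighbourhood one block at a time. A direct estimate would multiply the error by about $p^{-b}$ for each block, and would soon exhaust the initial precision. We show that almost all blocks multiply it by only $n^\sigma$. The price is a drop in the order of uniformity from $r_{t-1}$ to $r_t$. We can afford this because the number of blocks does not depend on $k$.

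To prove this we expand a high moment of the error into signed subgraph counts. Each subgraph in the expansion has either a large matching or a large independent set of vertices of small positive degree. In both cases bounded-order uniformity gives many independent cancellations.

Theorem~\ref{thm:main} then follows by the reservoir method, arranged as in~\cite{ABHKP}. We work with $(k+1)$-paths, from which well-separated vertices can be deleted without destroying the $k$-path.

\subsection{Main lemmas}

\begin{lemma}[Inheritance lemma]\label{lem:inherit}
Let $1\le t\le\tau$. Let $F$ be a graph with $O(1)$ vertices and maximum degree at most $b$, and let $B\subseteq V(F)$ with $|B|\le b$. Let $S$ and $S_u$, $u\in V(F)$, be subsets of $\Omega\subseteq V$ of size at least $n^{8\gamma}$ which are $(t-1)$-uniform for $\Omega$. Then all but
\[
O(n^{-3})\,p^{e(F)}\prod_u|S_u|
\]
embeddings $x$ of $F$ with $x_u\in S_u$ have the following property: the set $S\cap N(x_B)$ has size $(1\pm\eps_t/2)p^{|B|}|S|$ and is $t$-uniform for $\Omega\setminus x_{V(F)}$.
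\end{lemma}

We also use the following standard estimate.

\begin{lemma}\label{lem:degree}
If $S$ is $(2,\eps)$-uniform for $Z$ and $p|Z|\ge1/\eps$, then at most $20\eps|S|$ vertices of $S$ have fewer than $p|Z|/2$ neighbours in $Z$.
\end{lemma}

\begin{proof}
The mean of $(|N(x)\cap Z|-p|Z|)^2$ over $x\in S$ is at most $3\eps p^2|Z|^2+2p|Z|\le5\eps p^2|Z|^2$. Apply Markov's inequality.
\end{proof}

Put $h=k+1$. Let $K$ be a clique with at most $h+1$ vertices, and let $t=\lceil|K|/b\rceil$. We call $K$ \emph{good} if $N(K)$ has size $(1\pm\eps_t)p^{|K|}n$ and is $t$-uniform for $V\setminus K$. We call $K$ \emph{clean} if all its subsets are good. By typicality, every single vertex is clean.

A \emph{walk} is a sequence of vertices in which any $h+1$ or fewer consecutive terms are distinct and form a clean clique. An \emph{end} is a walk with $h$ terms. An \emph{extension} of an end $\bx$ is a sequence $\by$ such that $\bx\by$ is a walk. If $\by$ has $a$ terms, its \emph{mass} is $(p^hn)^{-a}$. For bounded $a$, the extensions of $\bx$ with $a$ terms have total mass at most $1+O(\eps)$. Those which repeat a vertex, or meet a given set of bounded size, have total mass $O(1/(p^hn))=o(1)$.

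Let $\ell=h\lceil4h/\gamma\rceil$. An end is \emph{$\kappa$-connected} to $X$ if its extensions by $\ell$ vertices of $X$ have total mass at least $\kappa$. Removing boundedly many vertices from $X$ changes this mass by $o(1)$.

\begin{lemma}[Connection lemma]\label{lem:connect}
Fix $\kappa>0$. If disjoint ends $\bx$ and $\by$ are $\kappa$-connected to $X$, then there is an $h$-path consisting of $\bx$, then $2\ell$ vertices of $X$, and then $\by$ in reverse order.
\end{lemma}

\begin{lemma}[Covering lemma]\label{lem:cover}
For every $\alpha>0$ there is a $\kappa>0$ such that the following holds. Let $v\in V$ and $X,Y,Z\subseteq V$ satisfy $|X|,|Z|\ge\alpha n$ and $|Y\cap N(v)|\ge\alpha pn$. Then there is an $h$-path $x_{-h},\dots,x_h$, with $x_0=v$ and all other vertices in $Y$, such that $(x_{-1},\dots,x_{-h})$ and $(x_1,\dots,x_h)$ are ends which are $\kappa$-connected to $X$ and to $Z$, respectively.
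\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\beta=1/(20(h+\ell))$, and let $\kappa$ be given by Lemma~\ref{lem:cover} for $\alpha=\beta^2/2$. A random choice gives disjoint sets $R_0,R_1,R_2,R_3$ of size $\lfloor\beta n\rfloor$ such that every vertex has at least $\beta pn/2$ neighbours in each. The \emph{reservoir} is $R=R_0\cup R_1\cup R_2$.

We build a sequence in which terms at distance at most $h$ are adjacent, by repeating the following \emph{move}. Suppose that the last $h$ terms form an end which is $\kappa/2$-connected to a set $X$ of unused vertices. Given a \emph{centre} $v$ and sets $Y,Z$, take the path from Lemma~\ref{lem:cover}. Attach it by Lemma~\ref{lem:connect}, using vertices of $X$ outside this path. The move uses $2(h+\ell)$ vertices besides $v$, and the new final end is $\kappa/2$-connected to what remains of $Z$.

\emph{Phase 1.} We use each vertex $v\in R$ once as a centre. The \emph{pool} is the unused part of $V\setminus(R\cup R_3)$, and it always has size at least $n/2$. We take $X$ and $Z$ to be the pool, except in the very first move, where there is nothing to attach and we take $X=R_0$. If $v$ has at least $\beta pn/4$ neighbours in the pool, then $Y$ is the pool. Otherwise $Y$ is the unused part of $R_3$.

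The pool only shrinks. Hence, at any time, all earlier centres of the second kind have fewer than $\beta pn/4$ neighbours in the current pool. By Lemma~\ref{lem:degree} there are $O(\eps n)=o(pn)$ of them. So every vertex retains at least $\beta pn/4$ unused neighbours in $R_3$, and all the moves are possible.

\emph{Phase 2.} We enlarge the pool to all unused vertices of $V\setminus R$. While it has more than $\beta^2n$ vertices, Lemma~\ref{lem:degree} provides a vertex $v$ of the pool with at least $\alpha pn$ neighbours in the pool. We make a move with centre $v$ and with $X,Y,Z$ all equal to the pool. In the last of these moves we take $Z=R_1$ instead. A non-empty set $L\subseteq V\setminus R$ of at most $\beta^2n$ vertices remains.

\emph{Phase 3.} We declare all vertices of $R$ unused again. We use each vertex of $L$ as a centre, as in Phase 1, with the unused part of $R_1$ as the pool and with $R_2$ in place of $R_3$. This consumes at most $\beta n/10$ vertices of $R$. So the pool always has at least $\beta n/2$ vertices, and the argument of Phase 1 applies. In the last move we take $Z=R_0$. We then close the sequence into a cycle through $R_0$, by Lemma~\ref{lem:connect}.

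In the resulting cyclic sequence every vertex occurs exactly once, except that some vertices of $R$ occur twice. For each of these, delete its occurrence as a centre in Phase 1. Any two deleted terms are separated by more than $k$ surviving terms. Hence terms which are now at distance at most $k$ were at distance at most $k+1=h$ before, and so they are adjacent. We have obtained the $k$th power of a Hamilton cycle.\qed

\section{Proof of Lemma~\ref{lem:inherit}}\label{sec:inherit}

Let $W(x,y)=p^{-1}$ if $xy\in E(G)$ and $W(x,y)=0$ otherwise, and let $U=W-1$. Then $|U|\le p^{-1}$ and
\begin{equation}\label{eq:square}
U^2=(p^{-1}-2)U+(p^{-1}-1).
\end{equation}
For a graph $J$ write $W_J=\prod_{uv\in E(J)}W(x_u,x_v)$, and define $U_J$ in the same way. The symbol $\E^*$ denotes an expectation in which the integrand is multiplied by the indicator that all the variables take distinct values. We use the standard consequence of the Cauchy--Schwarz inequality
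\begin{equation}\label{eq:CS}
\bigl|\E_{y,z}f(y)K(y,z)g(z)\bigr|\le\|f\|_2\|g\|_2\Bigl(\E_{y,y'}\bigl(\E_zK(y,z)K(y',z)\bigr)^2\Bigr)^{1/4}.
\end{equation}

The point of the next lemma is that the order $9m$ does not depend on $b$, and that no power of $p$ appears in the conclusion.

\begin{lemma}[Moment lemma]\label{lem:moment}
Let $m\ge2$ be even, let $F$ have maximum degree at most $b$, and let $B\subseteq V(F)$ with $|B|\le b$. Let $0<\theta<1$ satisfy $p^{-(b+9m)}\le\theta^{-1/8}$. Suppose that the sets $S$ and $S_u$, $u\in V(F)$, have size at least $\theta^{-3}$ and are $(9m,\theta)$-uniform for their union $\Omega$. Choose $x_u\in S_u$ uniformly and independently, and put
\[
D=\frac{|S\cap N(x_B)|}{p^{|B|}|S|}-1.
\]
Then $\E^*[W_FD^m]\le C\theta^m$, where $C$ depends only on $m$ and $v(F)$.
\end{lemma}

\begin{proof}
Form $F^+$ from $F$ by adding $m$ new vertices, called \emph{witnesses}, each with neighbourhood $B$. Put $S_u=S$ for each witness $u$. The maximum degree of $F^+$ is at most $b+m$. Expanding $U=W-1$ and using uniformity, we obtain
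\begin{equation}\label{eq:cancel}
\E_{z\in S_u}\prod_{y\in T}U(y,z)=O(\theta)\qquad\text{for $T\subseteq\Omega$ with $1\le|T|\le9m$.}
\end{equation}

\begin{claim}\label{cl:matching}
Let $J\subseteq F^+$ have a matching $M$ with $\nu\le4m$ edges. Assign to each edge $e$ of $J$ a kernel $\Phi_e\in\{U,W\}$, with $\Phi_e=U$ for all $e\subseteq V(M)$. Then
\[
\Bigl|\E^*\prod_{e\in E(J)}\Phi_e\Bigr|\le O(\theta^{\nu/4})\cdot\E^*\prod_{e\in E(J-V(M))}|\Phi_e|.
\]
\end{claim}

\begin{proof}
Fix distinct values for the variables outside $V(M)$. Let $y_j,z_j$ be the variables of the $j$th edge of $M$. The factors involving $\by$ or $\bz$ can be written as $f(\by)K(\by,\bz)g(\bz)$, where $|f|,|g|\le p^{-\nu(b+m)}$ and
\[
K(\by,\bz)=\one[y_1,\dots,y_\nu\text{ are distinct}]\prod_{j=1}^\nu\Bigl(\one[z_j\notin\by]\prod_{i\in I_j}U(y_i,z_j)\Bigr)
\]
for some sets $I_j\subseteq[\nu]$ with $j\in I_j$. The remaining distinctness conditions are included in $f$ and $g$.

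Suppose that neither $\by$ nor $\by'$ has a repeated entry. Then $\E_{\bz}K(\by,\bz)K(\by',\bz)$ is a product of $\nu$ averages, one over each $z_j$, and each is at most $p^{-2\nu}$ in absolute value. If $y_j\notin\by'$, then $U(y_j,z_j)$ occurs exactly once in the $j$th average. Dropping the restriction $z_j\notin\by\cup\by'$ changes this average by $O(p^{-2\nu}\theta^3)$. After reducing squares by~\eqref{eq:square}, we can apply~\eqref{eq:cancel} to every term. So in this case the $j$th average is $O(p^{-2\nu}\theta)$.

Given $\by'$, the events $y_j\in\by'$ are independent and have probability $O(\theta^3)$. Therefore
\[
\E_{\by,\by'}\bigl(\E_{\bz}K(\by,\bz)K(\by',\bz)\bigr)^2=O\bigl((p^{-4\nu}\theta^2)^\nu\bigr).
\]
By~\eqref{eq:CS}, the average of $fKg$ is $O\bigl((p^{-2b-2m-\nu}\theta^{1/2})^\nu\bigr)=O(\theta^{\nu/4})$. Now average over the other variables.
\end{proof}

The case $\nu=1$ is the usual edge-removal step of sparse counting lemmas, as in~\cite{CFZ}. Writing $W=1+U$ on one edge and using induction on the number of edges, it gives $\E^*W_J=O(1)$. Since $|U|\le W+1$, we have
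\begin{equation}\label{eq:bounded}
\E^*W_J=O(1)\quad\text{and}\quad\E^*|U_J|=O(1)\qquad\text{for all }J\subseteq F^+.
\end{equation}

\begin{claim}\label{cl:indep}
If $J\subseteq F^+$ has an independent set $I$ of $m$ vertices whose degrees lie between $1$ and $9m$, then $\E^*U_J=O(\theta^m)$.
\end{claim}

\begin{proof}
Fix distinct values for the variables outside $I$. For $u\in I$, let $g_u(z)$ be $0$ if $z$ is one of these values, and $\prod_{v\colon uv\in E(J)}U(x_v,z)$ otherwise. Then $|g_u|\le\theta^{-1/8}$, and $\E_{z\in S_u}g_u(z)=O(\theta)$ by~\eqref{eq:cancel}.

By inclusion--exclusion, $\E^*\prod_{u\in I}g_u(x_u)$ is a linear combination, with bounded coefficients, of terms indexed by the partitions of $I$. In each term the variables of each class are required to be equal, and the term factorises over the classes. A singleton contributes $O(\theta)$. A class of size $a\ge2$ contributes at most
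\begin{equation}\label{eq:class}
\theta^{3(a-1)}\theta^{-a/8}\le\theta^a
\end{equation}
in absolute value. So every term is $O(\theta^m)$. Average over the other variables, using~\eqref{eq:bounded}.
\end{proof}

Now let $J$ be a spanning subgraph of $F^+$ in which no witness is isolated. We claim that
\begin{equation}\label{eq:each}
\E^*U_J=O(\theta^m).
\end{equation}
If $J$ has a matching with $4m$ edges, this follows from Claim~\ref{cl:matching} and~\eqref{eq:bounded}. Otherwise $J$ has a vertex cover of size less than $8m$. If at least $m$ non-isolated vertices lie outside this cover, apply Claim~\ref{cl:indep} to $m$ of them. If not, then $J$ has fewer than $9m$ non-isolated vertices, and Claim~\ref{cl:indep} applies to the witnesses. This proves~\eqref{eq:each}.

For an injective $x=(x_u)_{u\in V(F)}$ define
\[
\xi(z)=\one[z\notin x_{V(F)}]\Bigl(\prod_{u\in B}W(x_u,z)-1\Bigr),
\]
and let $P=\E_{z\in S}\,\xi(z)$ and $Q=\E^*_{z_1,\dots,z_m\in S}\,\xi(z_1)\cdots\xi(z_m)$. Expanding every $W$ as $1+U$ shows that $\E^*[W_FQ]$ is the sum of $\E^*U_J$ over precisely the graphs $J$ in~\eqref{eq:each}. Hence $\E^*[W_FQ]=O(\theta^m)$.

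As $|\xi|\le\theta^{-1/8}$, inclusion--exclusion and~\eqref{eq:class} give $Q=P^m+O\bigl(\sum_{j=2}^m\theta^j|P|^{m-j}\bigr)$. Since $m$ is even, Young's inequality yields $P^m\le2Q+O(\theta^m)$. Moreover $D=P+O(\theta)$. Thus $D^m\le2^{m+1}Q+O(\theta^m)$. Multiply by $W_F\ge0$, take $\E^*$, and use~\eqref{eq:bounded}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inherit}]
Fix $T\subseteq\Omega$ with $|T|\le r_t$, and put $\theta=3\eps_{t-1}$. Since $r_{t-1}=r_t+9m_t$, the sets $S\cap N(T)$ and $S_u\setminus T$ are $(9m_t,\theta)$-uniform for $\Omega\setminus T$. By~\eqref{eq:const} they have size at least $\theta^{-3}$, and $p^{-(b+9m_t)}\le\theta^{-1/8}$. We apply Lemma~\ref{lem:moment} to them with $m=m_t$.

If an embedding $x$ avoids $T$ and violates
\begin{equation}\label{eq:goal}
|S\cap N(x_B\cup T)|=(1\pm\eps_t/3)\,p^{|B|+|T|}|S|,
\end{equation}
then $|D|\ge\eps_t/4$. By Markov's inequality, the number of such embeddings is at most $p^{e(F)}\prod_u|S_u|$ times $O(n^{-\sigma m_t})=O(n^{-r_t-3})$. There are $O(n^{r_t})$ choices of $T$. Every embedding that satisfies~\eqref{eq:goal} for all the sets $T$ it avoids, including $T=\emptyset$, has the required property.
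\end{proof}

\section{Proofs of Lemmas~\ref{lem:connect} and~\ref{lem:cover}}\label{sec:connect}

Consider a sequence of $a=O(1)$ vertices in which terms at distance at most $h$ are adjacent. Its \emph{weight} is $n^{-a}p^{-e}$, where $e$ is the number of edges of an $h$-path on $a$ vertices. The walks with $a$ terms have total weight at most $1+O(\eps)$. We call the sequence \emph{broken} if it is not a walk but becomes one when its last term is removed.

\begin{lemma}\label{lem:broken}
For bounded $a$, the broken sequences with $a$ terms have total weight $\beta_a=O(n^{-3})$. Consequently, the walks with $a$ terms have total weight $1+O(\eps)$.
\end{lemma}

\begin{proof}
We have $\beta_1=0$. Let $2\le a\le h+1$ and let $x_1,\dots,x_a$ be broken. Suppose first that all proper subsets of this clique are good, so that the clique itself is not good. Let $t=\lceil a/b\rceil$, and let $K$ consist of the first $(t-1)b$ terms. Apply Lemma~\ref{lem:inherit} with $S=S_u=N(K)$ and $\Omega=V\setminus K$, where $F$ is a clique on $a-|K|$ vertices and $B=V(F)$. Summing over $K$, we see that sequences of this kind have total weight $O(n^{-3})$.

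Otherwise the sequence is still broken after some $x_i$ with $i<a$ is deleted. The clique $\{x_1,\dots,x_{a-1}\}\setminus\{x_i\}$ is good. So, given the other terms, there are at most $2p^{a-1}n$ choices for $x_i$. Hence $\beta_a\le2a\beta_{a-1}+O(n^{-3})$.

For $a>h+1$, the last $h+1$ terms are broken and the earlier terms form a backward extension, so $\beta_a\le2\beta_{h+1}$. Finally, adding one term multiplies the total weight of the walks by $1\pm\eps$, apart from the loss of the broken sequences.
\end{proof}

\subsection{The Connection lemma}

Let $\mu$ be the measure on ends given by their weights, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. For functions $f,g$ on ends put
\[
\Sigma(f,g)=\sum\mu(\bx)(p^hn)^{-h}f(\bx)g(\by),
\]
where the sum is over pairs of ends for which $\bx\by$ is a walk. The next lemma is a one-sided relative of the mixing estimates for walks on high-dimensional expanders~\cite{DD}.

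\begin{lemma}\label{lem:mix}
For $f,g\ge0$ we have $\Sigma(f,g)\le\mu(f)\mu(g)+O(\sqrt\eps)\|f\|\|g\|$. For sets $A,B$ of ends we have $\Sigma(\one_A,\one_B)\ge\mu(A)\mu(B)-O(\sqrt\eps)$.
\end{lemma}

\begin{proof}
For a graph $F$ on $[2h]$ and $x\in V^{2h}$, let $\omega_F(x)=W_F(x)$ if all cliques of $F$ are mapped to clean cliques, and $\omega_F(x)=0$ otherwise. Put
\[
\Sigma_F=\E\,f(x_1,\dots,x_h)\,g(x_{h+1},\dots,x_{2h})\,\omega_F(x).
\]
Start with the two cliques $[1,h]$ and $[h+1,2h]$, for which $\Sigma_F=\mu(f)\mu(g)$. Add the edges $ij$ with $i\le h<j\le i+h$ in order of non-decreasing $j-i$. At the end $\Sigma_F=\Sigma(f,g)$. At every stage the interval spanned by any edge is a clique. So, in the subgraph induced by an interval, averaging over the first or last variable costs a factor of at most $1+\eps$.

Suppose that $ij$ is added to $F$. Since $\omega_{F+ij}\le\omega_FW(x_i,x_j)$, we have
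\[
\Sigma_{F+ij}-\Sigma_F\le\E\,fg\,\omega_F\,U(x_i,x_j).
\]
No edge of $F$ joins $[1,i]$ to $[j,2h]$. Fix the variables of the clique $M=[i+1,j-1]$. We may assume that their image is clean, and we put $S=N(x_M)$. Averaging over $x_1,\dots,x_{i-1}$ and over $x_{j+1},\dots,x_{2h}$, with the factors of $\omega_F$ that involve them, turns $f$ and $g$ into functions $\tilde f(x_i)$ and $\tilde g(x_j)$. We include in these the conditions that $x_M\cup\{x_i\}$ and $x_M\cup\{x_j\}$ be clean. The last expectation is then at most
\[
2\,\E_{x_M}\,\omega_{F[M]}\,\bigl|\E_{y,z\in S}\,\tilde f(y)U(y,z)\tilde g(z)\bigr|.
\]
The set $S$ is $(2,\eps)$-uniform for itself, and $p^{-4}/|S|\le\eps^2$. So~\eqref{eq:CS} bounds the inner average by $O(\sqrt\eps)\|\tilde f\|_{L^2(S)}\|\tilde g\|_{L^2(S)}$. The averaging that defines $\tilde f$ has total mass at most $2$. By the Cauchy--Schwarz inequality, and then by averaging over $x_{j-1},\dots,x_{h+1}$ in turn,
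\[
\E_{x_M}\,\omega_{F[M]}\|\tilde f\|_{L^2(S)}^2=O\bigl(\E\,f^2\omega_{F[1,j-1]}\bigr)=O(\|f\|^2).
\]
The same holds for $g$. Hence each added edge increases $\Sigma_F$ by at most $O(\sqrt\eps)\|f\|\|g\|$, which proves the first assertion.

For the second, write $\Sigma(\one_A,\one_B)=\Sigma(1,1)-\Sigma(1-\one_A,1)-\Sigma(\one_A,1-\one_B)$. By Lemma~\ref{lem:broken}, both $\Sigma(1,1)$ and $\mu(1)$ are $1+O(\eps)$. Apply the first assertion to the other two terms.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:connect}]
Let $f_0=\one_{\{\bx\}}/\mu(\bx)$, so that $\|f_0\|\le n^{h/2}$. For $i\ge1$, define $f_i$ by letting $\mu(\bz)f_i(\bz)$ be the total mass of the extensions of $\bx$ which have $ih$ terms and finish with the end $\bz$. Then $\mu(f_i)\le2$, and by Lemma~\ref{lem:mix}
\[
\|f_{i+1}\|^2=\Sigma(f_i,f_{i+1})\le4+O(\sqrt\eps)\|f_i\|\|f_{i+1}\|.
\]
Thus $\|f_{i+1}\|\le2+O(n^{-\gamma/4})\|f_i\|$, and the choice of $\ell$ gives $\|f_{\ell/h}\|\le3$. By the Cauchy--Schwarz inequality, a family of $\ell$-term extensions of $\bx$ with total mass $\kappa'$ finishes in a set of ends of measure at least $(\kappa'/3)^2$. The same holds for $\by$.

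Consider pairs of $\ell$-term extensions of $\bx$ and $\by$ in $X'=X\setminus(\bx\cup\by)$ whose $2\ell$ vertices are all distinct. Their total product mass is at least $\kappa^2/2$. Splitting $X'$ at random, we find a partition $X'=X_1\cup X_2$ for which a $4^{-\ell}$ fraction of this mass has the first extension in $X_1$ and the second in $X_2$. So the repetition-free extensions of $\bx$ in $X_1$ have mass $\Omega(1)$, and so do those of $\by$ in $X_2$.

Let $A$ be the set of final ends of the former, and let $B$ be the set of reversed final ends of the latter. Both have measure $\Omega(1)$, so $\Sigma(\one_A,\one_B)>0$ by Lemma~\ref{lem:mix}. Hence two of these extensions fit together to give the required path.
\end{proof}

\subsection{The Covering lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Put $x_0=v$, and choose $x_1,\dots,x_{h+\ell}$ and then $x_{-1},\dots,x_{-h-\ell}$ as follows. The vertex $x_i$ is to lie in $X$, $Y$ or $Z$ according as $i<-h$, $|i|\le h$ or $i>h$. At any time, let $C_i$ consist of the vertices of this set which are adjacent to all the chosen $x_j$ with $|i-j|\le h$. Let $d_i\le h$ be the number of these $j$. When its turn comes, $x_i$ is chosen uniformly from $C_i$.

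We stop if the chosen sequence ceases to be a walk, or if $|C_i|<\alpha(p/3)^{d_i}n$ for some $i$ not yet treated. Each possible sequence, up to and including the step at which we stop, arises with probability $O(n)$ times its weight. By Lemma~\ref{lem:broken}, we therefore stop for the first reason with probability $O(n^{-2})$.

When $x_j$ is chosen, $C_j$ is a positive proportion of $N(K)$, where $K$ is the clean clique formed by its chosen neighbours. Apply Lemma~\ref{lem:degree} to $N(K)$ and each of the sets $C_i\setminus K$. It shows that we stop for the second reason with probability $O(\eps)$.

So the process succeeds with probability $1-o(1)$, and the walks it can produce have total weight $\Omega(1/n)$. The possible middle parts $x_{-h},\dots,x_h$ have total weight at most $2/n$, and those with a repeated vertex have total weight $o(1/n)$. For each middle part, the extensions into $X$ on the left have mass at most $2$, and so do those into $Z$ on the right. Hence, for some repetition-free middle part, both masses are $\Omega(1)$.
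\end{proof}

\section{Embedding all graphs of bounded degree}\label{sec:univ}

We now prove Theorem~\ref{thm:univ}. Like R\"odl and Ruci\'nski~\cite{RR} in their proof of the blow-up lemma, we embed by a sequence of random perfect matchings. We use the Hajnal--Szemer\'edi theorem~\cite{HS}: a graph of maximum degree at most $\Delta$ has a partition into $\Delta+1$ independent sets whose sizes differ by at most one. We also use Pyber's theorem~\cite{Pyb}: there is a constant $C$ such that every graph with $v\ge2$ vertices and at least $Cv\log v$ edges has a $3$-regular subgraph.

\subsection{The embedding process}

Let $H$ have $n$ vertices and maximum degree at most $k$. Fix $\lfloor n/k\rfloor$ disjoint $k$-sets in $V(H)$, and assign each vertex at random to one of $\tau$ \emph{stages}. Consider the events that a given vertex has more than $b$ neighbours in some stage, and that a given $k$-set misses some stage. Each has probability at most $\tau e^{-k/(3\tau)}$ and depends on at most $k(k+1)$ others. As $k$ is large compared with $\tau$, the local lemma gives an assignment avoiding them all.

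Apply the Hajnal--Szemer\'edi theorem to the square of $H$ within each stage. We obtain a partition of $V(H)$ into $a=O(1)$ independent sets $X_1,\dots,X_a$ of size $\Theta(n)$, such that every vertex has at most one neighbour in each $X_i$. Number them so that the stage $t(i)$ of $X_i$ is non-decreasing, and put $t(0)=0$. A random choice gives a partition $V=V_1\cup\dots\cup V_a$ with $|V_i|=|X_i|$ in which every $V_i$ is $0$-uniform for $V$. Write $\Omega_i=V_{i+1}\cup\dots\cup V_a$.

In round $i$ we define a bijection $\varphi\colon X_i\to V_i$. For $w\in X_j$ with $j>i$, let $d_i(w)$ be the number of neighbours of $w$ in $X_1\cup\dots\cup X_i$. Let $C_i(w)$ be the set of vertices of $V_j$ adjacent to the images of all these neighbours. Put $L_0=\lceil\log n\rceil$ and $L_i=L_{i-1}^{k+17}$. After round $i$ we require the following for all $j>i$.
\begin{itemize}
\item[(I1)] For each $w\in X_j$, the set $C_i(w)$ has size $(1\pm\eps_{t(i)})p^{d_i(w)}|V_j|$ and is $t(i)$-uniform for $\Omega_i$.
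\item[(I2)] For each $v\in V_j$, the sum $\Lambda_i(v)=\sum_{w\in X_j\colon v\in C_i(w)}p^{-d_i(w)}$ lies between $n/L_i$ and $nL_i$.
\end{itemize}
Both hold for $i=0$.

To describe round $i$, write $L=L_{i-1}$ and $C(u)=C_{i-1}(u)$. Each $u\in X_i$ draws uniform \emph{samples} from $C(u)$: one \emph{favourite}, a \emph{short list} of $L^4$ samples and a \emph{long list} of $L^{k+15}$ samples. It is also declared \emph{active} with probability $L^{-2}$. All these choices are independent.

In a fixed order, we map each active vertex to its favourite unless that is already taken. Let $X'\subseteq X_i$ and $V'\subseteq V_i$ be the remaining vertices. By any fixed rule, we choose a bijection $X'\to V'$ that sends each vertex into one of its lists. We stop if there is none, or if (I1) or (I2) then fails.

If all rounds succeed, then $\varphi$ embeds $H$. So it suffices to show that the probability of reaching round $i$ and stopping there is $o(1)$. All bad events below are intersected with the event that round $i$ is reached. Note that a vertex draws at most $L$ samples in an earlier round, and at most $L_i$ in round $i$.

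\subsection{The matching exists}

Let $S$ be one of the sets $C(u)$ or $C(u)\cap N(v)$, where $u\in X_i$ and $v\in\Omega_i$. By (I1) and (I2), the expected number of active vertices whose favourite lies in $S$ is $O(|S|/L)$. As $|S|\ge n^{8\gamma}$, Chernoff's inequality shows that with high probability
\begin{equation}\label{eq:half}
\text{favourites of active vertices occupy at most half of each such $S$.}
\end{equation}

Let $\Gamma$ be the bipartite graph between $X_i$ and $V_i$ given by the short lists. With high probability $\Gamma[X',V']$ has minimum degree at least $\log^2n$. For vertices of $X'$ this follows from~\eqref{eq:half} and Chernoff's inequality. For $v\in V_i$, the events that $u$ is inactive and has $v$ on its short list are independent. By (I2) their probabilities sum to $\Omega(L^3)$, so Chernoff's inequality applies again.

Put $z_0=\lfloor n/L^{k+13}\rfloor$.

\begin{claim}\label{cl:cubic}
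With high probability $\Gamma$ has no $3$-regular subgraph with at most $z_0$ vertices on each side.
\end{claim}

\begin{proof}
There are at most $\binom nz^2z^{3z}\le(e^2n^2z)^z$ possible such subgraphs with $z$ vertices on each side. Fix one, and let $T_w$ be the neighbourhood in it of $w\in X_i$. For $T_w\subseteq C(w)$ to hold, each of the $d_{i-1}(w)$ earlier neighbours of $w$ must draw a sample in $N(T_w)$. By (I1), each does so with probability at most $2Lp^3$, given the preceding rounds. These neighbours are distinct for distinct $w$.

After that, the short list of $w$ contains $T_w$ with probability at most $(L^4/|C(w)|)^3$. So the subgraph appears with probability at most $\bigl(O(L^{k+12})n^{-3}\bigr)^z$. Finally, $\sum_{1\le z\le z_0}\bigl(O(L^{k+12})z/n\bigr)^z=o(1)$.
\end{proof}

\begin{claim}\label{cl:hole}
With high probability, for all $A\subseteq X_i$ and $Z\subseteq V_i$ of size $z_0$, some vertex of $A$ has a vertex of $Z$ on its long list.
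\end{claim}

\begin{proof}
Fix $A$ and $Z$. Say that $w\in A$ is \emph{lost in round} $j<i$ if $j$ is least with $|C_j(w)\cap Z|<(p/2)^{d_j(w)}|Z|$. For this to happen, $w$ must have a neighbour in $X_j$ which draws a sample adjacent to less than a $p/2$ fraction of $C_{j-1}(w)\cap Z$. Given the preceding rounds, this has probability $O(\eps L)$ by Lemma~\ref{lem:degree}, independently for distinct $w$. So at least $z_0/(2a)$ vertices are lost in round $j$ with probability at most $2^{z_0}O(\eps L)^{z_0/(2a)}=n^{-\Omega(z_0)}$.

If $w$ is never lost, then each of its samples lies in $Z$ with probability $\Omega(z_0/n)$. Its long list therefore misses $Z$ with probability $e^{-\Omega(L^2)}$. Hence the pair $A,Z$ fails with probability $n^{-\Omega(z_0)}$. There are only $\binom n{z_0}^2=e^{O(z_0\log\log n)}$ pairs.
\end{proof}

Suppose that the required bijection does not exist. By Hall's theorem there are $A\subseteq X'$ and $Z\subseteq V'$ with $|A|+|Z|>|X'|$ such that no list of a vertex of $A$ meets $Z$. By Claim~\ref{cl:hole}, one of these two sets has fewer than $z_0$ elements. In $\Gamma[X',V']$ that set has fewer neighbours than elements. Together with its neighbours it therefore spans a graph of average degree at least $\log^2n$. By Pyber's theorem this contradicts Claim~\ref{cl:cubic}.

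\subsection{The invariants are preserved}

For (I2), fix $v\in V_j$ with $j>i$. The term of $\Lambda_{i-1}(v)$ belonging to $w$ is unchanged if $w$ has no neighbour in $X_i$. If $w$ has the neighbour $u\in X_i$, the term is multiplied by $p^{-1}\one[\varphi(u)\in N(v)]$. Distinct $w$ have distinct $u$, and all terms of $\Lambda_i(v)$ are at most $p^{-k}\le n^{1-\eta}$.

The event $\varphi(u)\in N(v)$ requires $u$ to draw a sample in $N(v)$. This has probability $O(L^{k+15}p)$, independently for distinct $u$. By Chernoff's inequality, $\Lambda_i(v)=O(L^{k+16}n)$ with probability $1-o(1/n)$.

For the lower bound, expose the activities and favourites in the fixed order. As long as at most half of $C(u)\cap N(v)$ is taken, $u$ is mapped to a favourite in $N(v)$ with conditional probability at least $pL^{-2}/3$. So we can couple these events with independent trials of that probability, in such a way that they include all successful trials whenever~\eqref{eq:half} holds. Chernoff's inequality gives $\Lambda_i(v)\ge n/(6L^3)$, unless~\eqref{eq:half} fails or an event of probability $o(1/n)$ occurs. Thus (I2) holds with high probability.

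For (I1), let $t=t(i)$, and let $i_0$ be the last index with $t(i_0)=t-1$. Condition on the first $i_0$ rounds, and put $Y=X_{i_0+1}\cup\dots\cup X_i$. Fix $w\in X_j$ with $j>i$, and let $B$ be its set of neighbours in $Y$. Take the smallest subset of $Y$ which contains $B$ and, with each vertex, all its neighbours in earlier classes of $Y$. Let $F$ be the subgraph of $H$ induced by this subset. Then $v(F)=O(1)$, and both $|B|$ and the maximum degree of $F$ are at most $b$.

Put $S=C_{i_0}(w)$ and $S_u=C_{i_0}(u)$. If $u$ has $e_u$ earlier neighbours in $F$, then by (I1) for the earlier rounds its samples are drawn from a set of size at least $p^{e_u}|S_u|/2$. Since $\varphi(u)$ is one of these samples, any given embedding $x$ of $F$ satisfies
\[
\mathbb{P}\bigl(\varphi|_{V(F)}=x\bigr)\le\prod_{u\in V(F)}\frac{2L_i}{p^{e_u}|S_u|}=\frac{(\log n)^{O(1)}}{p^{e(F)}\prod_u|S_u|}.
\]
We have $C_i(w)=S\cap N(\varphi(B))$. By Lemma~\ref{lem:inherit} with $\Omega=\Omega_{i_0}$, property (I1) fails for $w$ with probability at most $n^{-3}(\log n)^{O(1)}$. A union bound over $w$ completes the proof of Theorem~\ref{thm:univ}.\qed

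\section{Concluding remarks}\label{sec:conc}

\paragraph{\bf The order of typicality}
Our method needs more than degrees and codegrees. Consider the graph on the points of $\mathrm{PG}(2r-1,q)$ in which distinct points are adjacent when they are orthogonal under a symplectic form. For fixed $r\ge2$ and large $q$ it is $(1/q,2,n^{-1/4})$-typical. Yet the common neighbourhood of a clique of $r$ linearly independent points is a complete graph, although $r$ is only about $\frac12\log_qn$. So for $s=2$ inheritance does break down at the square-root barrier. This graph has very large cliques, however, so the example leaves the embedding problem open.

\begin{question}
Does $\lambda\le(d/n)^{(1/2+o_k(1))k}n$ force the $k$th power of a Hamilton cycle in an $(n,d,\lambda)$-graph?
\end{question}

\medskip
\paragraph{\bf Cliques}
By Theorem~\ref{thm:main}, for large $k$ a $K_{k+1}$-free graph of density $n^{-(1-\eta)/k}$ must contain a set of boundedly many vertices whose common neighbourhood has atypical size. In particular, generalised Paley graphs cannot show that the bound in Morris's theorem is tight for large $k$ at the extreme density $n^{-1/(2k-1)}$. In $G(n,p)$, cliques and clique factors already appear at $p=n^{-(2+o_k(1))/k}$. We do not know whether typical graphs behave in the same way, so the exponent in Theorem~\ref{thm:univ} may not be optimal.

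\end{document}
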